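\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\G}{G}
\DeclareMathOperator{\SKh}{SKh}
\DeclareMathOperator{\im}{im}
\newcommand{\Khr}{\widetilde{\mathrm{Kh}}}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\F}{\mathcal F}
\newcommand{\bi}{\mathbf i}
\newcommand{\bd}{\mathbf d}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{[\![#1]\!]}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
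\numberwithin{equation}{section}

\begin{document}

\title[Ext branching laws detect the unknot]{Ext branching laws for the $p$-adic general linear group detect the unknot}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach to every knot $K$ irreducible representations $\pi_1$ of $\GL_n(F)$ and $\pi_2$ of $\GL_{n-1}(F)$, where $F$ is a $p$-adic field, such that all the groups $\Ext^i_{\GL_{n-1}(F)}(\pi_1,\pi_2)$ vanish if and only if $K$ is the unknot. We also show that the reduced Khovanov homology of every knot occurs, up to an exterior algebra, as the Ext branching space of a pair of irreducible representations.
\end{abstract}

\maketitle

\section{Introduction}

Fix a non-archimedean local field $F$ of characteristic zero and write $\G_n=\GL_n(F)$. For irreducible smooth representations $\pi_1$ of $\G_n$ and $\pi_2$ of $\G_{n-1}$, Prasad \cite{Pr} initiated the study of the finite dimensional spaces $\Ext^i_{\G_{n-1}}(\pi_1,\pi_2)$ and computed their Euler characteristic.

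Degree zero is well understood. The Hom space has dimension at most one \cite{AGRS}. Chan determined when it is non-zero, first for representations of Arthur type \cite{Ch1}, as conjectured by Gan, Gross and Prasad \cite{GGP}, and then in general \cite{Ch2}; see \cite{Pa} for an algorithm. The higher groups vanish for generic pairs, by Chan and Savin \cite{CS}.

Qadri \cite{Qa} posed the corresponding problem in all degrees: \emph{classify the irreducible pairs with $\Ext^*_{\G_{n-1}}(\pi_1,\pi_2)\neq0$.} For pairs of Arthur type the question goes back to \cite{GGP}. Qadri solved it for products of discrete series and their Aubert-Zelevinsky duals, where the answer is a matching condition on parameters called strong Ext relevance. Chan and Qadri \cite{CQ} later proved a non-vanishing theorem for strong Ext relevant pairs, and Chan and Zhou \cite{CZ} computed Ext groups on a single group when one argument is a Speh module. These answers are expressed through segments and Young diagrams.

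We show that the general problem contains the problem of recognising the unknot.

\begin{theorem}\label{thm unknot}
To every diagram of a knot $K$ one can attach an integer $n$ and irreducible representations $\pi_1$ of $\G_n$ and $\pi_2$ of $\G_{n-1}$, both products of ladder representations, such that
\[ \Ext^i_{\G_{n-1}}(\pi_1,\pi_2)=0\ \text{ for all } i\geq 0 \]
if and only if $K$ is the unknot. The integer $n$ is polynomially bounded in the size of the diagram, and the multisegments of $\pi_1$ and $\pi_2$ can be written down in polynomial time.
\end{theorem}

Thus any complete Ext branching law is also a criterion for a knot to be trivial. We deduce this from a computation of all the Ext groups for a family of pairs indexed by tangles. By a \emph{tangle} we mean two disjoint arcs properly embedded in $D^2\times[0,1]$, with two endpoints on each end disc. A tangle $T$ has a sutured Khovanov homology $\SKh^*(T)$ with complex coefficients, recalled in Section \ref{ss khovanov}. We use only its cohomological grading, up to a shift.

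\begin{theorem}\label{thm formula}
Let $T$ be a tangle. The representations $\pi_1$ of $\G_n$ and $\pi_2$ of $\G_{n-1}$ attached to a diagram of $T$ in Definition \ref{def reps} are irreducible products of ladder representations. There are integers $s$ and $N\geq 2$ such that
\[ \sum_i \dim\Ext^i_{\G_{n-1}}(\pi_1,\pi_2)\,t^i=t^s(1+t)^N\sum_i\dim\SKh^i(T)\,t^i. \]
\end{theorem}

If $T$ is a strand tied in a knot $K$ next to a straight strand, then $\SKh^*(T)$ is the reduced Khovanov homology $\Khr{}^*(K)$. This gives the following.

\begin{corollary}
For every knot $K$ there is an irreducible pair $(\pi_1,\pi_2)$ such that, up to a shift of degree,
\[ \Ext^*_{\G_{n-1}}(\pi_1,\pi_2)\cong \Khr{}^*(K)\otimes{\textstyle\bigwedge^*}\C^N. \]
\end{corollary}

\begin{remark}
Our representations are in general not unitary. The theorems concern the problem for arbitrary irreducible pairs, and they do not settle the question of \cite{GGP} for pairs of Arthur type.
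\end{remark}

\subsection{Remarks on the Proof}
We draw $T$ so that its underpasses are short segments of a horizontal axis. What remains is a family of arcs which do not cross. Each arc defines a ladder representation, and the absence of crossings makes their product irreducible. Up to a twist and an auxiliary cuspidal factor, used as in \cite{Ch1}, this product is $\pi_1$. The representation $\pi_2$ is a product of two ladders.

The crossings appear on restriction to $\G_{n-1}$. A layer of the Bernstein-Zelevinsky filtration is the product of a derivative with a Gelfand-Graev representation, and the Gelfand-Graev factor supplies the missing underpasses. When all crossings are drawn in the same way, only one layer contributes, and a projective resolution turns its contribution into Khovanov's cube.

That Khovanov homology can be expressed through quiver Hecke algebras is known from categorified skew Howe duality; see Brundan and Stroppel \cite{BS}, Lauda, Queffelec and Rose \cite{LQR}, and especially Tubbenhauer \cite{Tu}. Section \ref{sec cube} proves the version of this idea that we need, using the deformation of Lee \cite{Lee}. The new point is its realisation by the restriction of irreducible representations.

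\subsection{Organization of the Paper}
Section \ref{sec prelim} collects the results that we quote. Section \ref{sec ladder} describes products of two ladder modules by planar diagrams, and Section \ref{sec cube} finds the Khovanov complex in them. The representations are constructed in Section \ref{sec construction}, and Section \ref{sec reduction} isolates the contributing layer. Theorems \ref{thm formula} and \ref{thm unknot} are proved in Sections \ref{sec proof formula} and \ref{sec proof unknot}. Section \ref{sec final} gives an example.

\section{Preliminaries}\label{sec prelim}

\subsection{Basic Notations}
Representations are smooth and complex. We write $\nu=|\det|$, and use $\times$ and $r_{(a,b)}$ for normalized parabolic induction and the normalized Jacquet functor. The Zelevinsky and Langlands classifications \cite{Ze} are denoted by $Z$ and $Q$, and $[a,b]$ is the segment $\{\nu^a,\dots,\nu^b\}$.

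A \emph{letter} is an integer and a \emph{word} is a finite sequence of letters. The \emph{content} of a word is the multiset of its letters. The letter $i$ stands for the character $\nu^{-i}$ of $\G_1$. A representation of finite length \emph{has content $\beta$} if all its irreducible subquotients have cuspidal support $\{\nu^{-i}:i\in\beta\}$. Recall that all Ext groups vanish between irreducible representations with different cuspidal supports.

Let $\varepsilon_p$ ($p\in\Z$) be an orthonormal basis of a lattice. Put $\delta_i=\varepsilon_{i+1}-\varepsilon_i$, and $1_I=\sum_{p\in I}\varepsilon_p$ for a finite set $I$.

\subsection{Quiver Hecke Algebras}
Let $R_\beta$ be the complex quiver Hecke algebra of type $A_\infty$ and content $\beta$ \cite{KL,Ro}. It is generated by idempotents $e(\bi)$, for the words $\bi$ of content $\beta$, by commuting \emph{dots} $x_r$, and by elements $\psi_r$ with $\psi_re(\bi)=e(s_r\bi)\psi_r$. It is graded by
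\[ \deg x_r=2,\qquad \deg\psi_re(\bi)=-\langle\delta_{i_r},\delta_{i_{r+1}}\rangle, \]
and it has an anti-involution fixing the generators. The relations are unchanged when a constant is added to all the dots. If $i_r\neq i_{r+1}$, then dots slide through $\psi_re(\bi)$ and
\begin{equation}\label{eq quadratic}
\psi_r^2e(\bi)=\begin{cases}(i_{r+1}-i_r)(x_r-x_{r+1})e(\bi)&\text{if }|i_r-i_{r+1}|=1,\\ e(\bi)&\text{otherwise.}\end{cases}
\end{equation}
On distinct letters the braid relations hold exactly.

We write $M\circ M'$ for the convolution product, which is exact in each variable and preserves projectives. It has a basis indexed by shuffles of basis vectors of $M$ and $M'$. A shuffle with resulting word $\bi$ adds to the degree the quantity
\begin{equation}\label{eq shuffle}
-\sum\langle\delta_{i_r},\delta_{i_{r'}}\rangle,\qquad\text{summed over $r<r'$ with $i_r$ from $M'$ and $i_{r'}$ from $M$.}
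\end{equation}
Modulo shorter shuffles, a dot acts as it does on the factor from which its letter comes.

We call $e(\bi)M$ a \emph{weight space}, and call $\bi$ a \emph{word of $M$} if it is non-zero. For finite dimensional modules with nilpotent dots, the dimensions of the weight spaces determine the composition factors. The graded analogue also holds \cite[Theorem 3.17]{KL}.

\begin{theorem}[\cite{Bo,BK,Ro}]\label{thm equivalence}
Representations of finite length and content $\beta$ form a category equivalent to that of finite dimensional $R_\beta$-modules with nilpotent dots. The equivalences take Jacquet functors to restriction functors, and take $\times$ to $\circ$ up to the order of the factors. They identify Ext groups of smooth representations with Ext groups over $R_\beta$.
\end{theorem}

Here one first passes to the Iwahori-Hecke algebra, whose completion at the central character $\beta$ is isomorphic to the completion of $R_\beta$, compatibly with parabolic subalgebras. Both algebras are finite over a Noetherian centre, so completion does not change these Ext groups.

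A simple module $M$ is \emph{real} if $M\circ M$ is simple.

\begin{theorem}[{\cite[\S4.2 and Proposition 3.2.5]{KKKO}}]\label{thm kkko}
\leavevmode
\begin{enumerate}
\item Let $M,M'$ be simple graded modules with $M$ real. If the graded classes of $M\circ M'$ and $M'\circ M$ agree up to a shift, then $M\circ M'$ is simple.
\item A product of real simple modules is simple if the product of any two of them is simple.
\end{enumerate}
\end{theorem}

\subsection{Derivatives and the Bernstein-Zelevinsky Filtration}
For a representation $\pi$ of $\G_n$, the right derivative $\pi^{(j)}$ is obtained from $r_{(n-j,j)}(\pi)$ by taking Whittaker coinvariants in the second factor. The left derivative ${}^{(j)}\pi$ is obtained from $r_{(j,n-j)}(\pi)$ by taking them in the first factor. The restriction of $\pi_1$ to $\G_{n-1}$ has a finite filtration \cite{BZ} whose layers $E_j$, $j\geq0$, satisfy
\begin{equation}\label{eq layers}
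\Ext^*_{\G_{n-1}}(E_j,\pi_2)\cong\Ext^*_{\G_{n-1-j}}\big(\nu^{1/2}\pi_1^{(j+1)},{}^{(j)}\pi_2\big)
\end{equation}
for irreducible $\pi_2$; see \cite[Lemma 2.4 and \S3.1]{CS}.

\subsection{Khovanov Homology of Tangles}\label{ss khovanov}
For a union $E$ of disjoint circles in the plane, put
\[ \K_z(E)=\C[z,X_C]/(X_C^2-z^2),\qquad \K(E)=\K_z(E)/(z), \]
with one variable $X_C$ for each circle $C$ and all variables of degree $2$. A saddle merging two circles acts by identifying their variables. A saddle splitting a circle into $C'$ and $C''$ acts by multiplication by $X_{C'}+X_{C''}$. Then $\K$ is Khovanov's functor \cite{Kh} and $\K_z$ is Lee's deformation. For a point $o$ on $C$ we also write $X_o$ for $X_C$.

Let $\br D$ be Bar-Natan's cube of resolutions of a diagram $D$, formed in the graded $\C$-linear category of dotted cobordisms \cite{BN1,BN2}. Up to homotopy equivalence and shifts, it is an isotopy invariant. When the horizontal strand of a crossing passes over the vertical one, the $0$-smoothing joins west to north and south to east. For a knot diagram with a marked point $o$, the cohomology of $\K\br D/X_o$ is $\Khr{}^*$.

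Let $E$ be a crossingless diagram with two lower and two upper endpoints. Form $\widehat E$ by joining the lower endpoints to each other, and likewise the upper ones. Mark points $o_-$ and $o_+$ on the two new arcs, and set
\begin{equation}\label{eq F}
\F(E)=\ker X_{o_+}/\im X_{o_+},\quad\text{computed on }\ \K(\widehat E)/X_{o_-}\K(\widehat E).
\end{equation}
This is an additive functor on dotted cobordisms. If both arcs of $E$ run from bottom to top and $E$ has $c$ circles, then $\F(E)=(\C[X]/X^2)^{\otimes c}$, and a dot on either arc acts by zero. Otherwise $\F(E)=0$. For a diagram $D$ of a tangle $T$ we put
\[ \SKh^*(T)=H^*(\F\br D). \]
This is the sutured Khovanov homology of \cite{GW}; the description \eqref{eq F} is in the spirit of \cite{LS}. Adding a two-strand braid at either end of $T$ only shifts $\SKh^*(T)$, since $\F$ kills one smoothing of each new crossing.

\begin{theorem}[Kronheimer-Mrowka {\cite[\S1]{KM}}]\label{thm km}
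A knot $K$ is trivial if and only if $\dim_\C\Khr{}^*(K)=1$.
\end{theorem}

\section{On Ladder Modules and their Diagrams}\label{sec ladder}

\subsection{Ladder Modules}
We regard integers also as positions on a line, and the letter $i$ as moving a particle from $i$ to $i+1$. Let $I,J\subset\Z$ be finite sets of the same size. A word is \emph{legal} for $(I,J)$ if, read from left to right, it carries the configuration $I$ to $J$, always moving an existing particle to a vacant position. Legal words exist exactly when
\begin{equation}\label{eq exists}
|I\cap(-\infty,p]|\geq|J\cap(-\infty,p]|\quad\text{for all }p.
\end{equation}
In that case they form a basis, in degree zero, of a simple module $L(I,J)$ \cite{KR}. The dots act by zero. The element $\psi_r$ interchanges $i_r$ and $i_{r+1}$ if $|i_r-i_{r+1}|>1$, and acts by zero otherwise. Letting all dots act instead by $\pm z$ defines modules $L^{\pm z}(I,J)$ which are free over $\C[z]$. They are self-dual, with the legal words as an orthonormal basis.

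If $I=\{a_1<a_2<\cdots\}$ and $J=\{b_1<b_2<\cdots\}$, then by \cite{KrL} the module $L(I,J)$ corresponds to the ladder representation
\begin{equation}\label{eq ladder}
Q([1-b_1,-a_1],[1-b_2,-a_2],\dots),
\end{equation}
with empty segments omitted. Ladder representations are real \cite{LM1,LM2}.

\subsection{Products of Two Ladder Modules}
A \emph{nested datum} $\bd$ consists of sets $I\subset I'$ and $J\subset J'$ such that both $(I,J)$ and $(I',J')$ have legal words. We put
\[ V(\bd)=L(I,J)\circ L(I',J'). \]
Given a word $\bi$, set $\lambda(0)=1_I+1_{I'}$ and $\lambda(r)=\lambda(r-1)+\delta_{i_r}$. We call the coordinates of $\lambda(r)$ \emph{labels}. The word is \emph{admissible} if all labels lie in $\{0,1,2\}$ and the last $\lambda(r)$ equals $1_J+1_{J'}$. Every word of $V(\bd)$ is admissible.

An admissible word has a planar diagram $D(\bi)$. At height $r$, draw a horizontal \emph{rung} from $i_r$ to $i_r+1$. Between heights $r$ and $r+1$, draw a vertical segment at each position where $\lambda(r)$ has label $1$. Each end of a rung meets exactly one vertical segment. So $D(\bi)$ is a disjoint union of arcs and of a number $c(\bi)$ of circles. Its endpoints are $I'\setminus I$ at the bottom and $J'\setminus J$ at the top.

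\begin{lemma}\label{lem orientations}
Let $\bi$ be admissible. The shuffle basis of $e(\bi)V(\bd)$ is in bijection with the orientations of $D(\bi)$ which point downwards at all endpoints. The letters coming from $L(I,J)$ are the rungs pointing right. There is an integer $d_0$, depending only on $\bd$, such that a basis vector has degree
\[ d_0+\#\{\text{anticlockwise circles}\}-\#\{\text{clockwise circles}\}. \]
\end{lemma}

\begin{proof}
A basis vector is a colouring of the letters by $1$ and $2$ whose two subwords are legal for $(I,J)$ and $(I',J')$. It splits $\lambda(r)$ into two configurations $\lambda^1(r)+\lambda^2(r)$. Direct a vertical segment upwards if its particle has colour $1$, and downwards otherwise. Direct a rung to the right if it has colour $1$, and to the left otherwise.

Where a label changes between $0$ and $1$, the rung and the vertical segment have the same colour. Where it changes between $1$ and $2$, they have opposite colours. In each case this says exactly that their directions agree along the curve. The endpoints carry particles of colour $2$. This gives the bijection.

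Put $u_r=\langle\delta_{i_r},\lambda^{c}(r)\rangle$, where $c$ is the colour other than that of the $r$-th letter. The $r$-th move changes $\langle\lambda^1,\lambda^2\rangle$ by $u_r$, so $\sum_ru_r=|J|-|I|=0$. With $d_0=\langle1_J-1_I,1_{I'}\rangle$, the degree \eqref{eq shuffle} is therefore
\[ d_0-\sum_{\text{colour }1}u_r=d_0-\frac12\sum_{\text{colour }1}u_r+\frac12\sum_{\text{colour }2}u_r. \]
Now $u_r=1$ if both vertical segments at the rung lie below it, $u_r=-1$ if both lie above it, and $u_r=0$ otherwise. Hence the degree is $d_0$ plus the total rotation number of the oriented diagram. An embedded arc from top to bottom has rotation number $0$, and a circle has rotation number $\pm1$.
\end{proof}

\begin{corollary}\label{cor simple}
The graded dimension of $e(\bi)V(\bd)$ is $q^{d_0}(q+q^{-1})^{c(\bi)}$ if $\bi$ is admissible and all arcs of $D(\bi)$ join the bottom to the top. Otherwise it is zero. The module $V(\bd)$ is simple.
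\end{corollary}

\begin{proof}
The formula follows from Lemma \ref{lem orientations}. By \eqref{eq shuffle}, reversing the order of the two factors replaces the degree $d$ of a shuffle by a constant minus $d$. Since $q+q^{-1}$ is symmetric, the two products have the same graded class up to a shift. Theorem \ref{thm kkko}(1) applies.
\end{proof}

\section{The Khovanov Complex on a Single Group}\label{sec cube}

\subsection{Weight Spaces}
Call $\bd$ \emph{closed} if $I=I'$ and $J=J'$. In that case let
\[ V_z=L^z(I,J)\circ L^{-z}(I,J), \]
formed over $\C[z]$, with the grading shifted so that $d_0=0$. It is free over $\C[z]$, and $V_z/zV_z=V(\bd)$.

For admissible $\bi$, give $D(\bi)$ the checkerboard colouring with white unbounded region. On $e(\bi)V_z$, put $X_r=x_r$ if the region above the $r$-th rung is white, and $X_r=-x_r$ otherwise.

\begin{lemma}\label{lem cyclic}
The operator $X_r$ depends only on the circle containing the $r$-th rung. These operators make $e(\bi)V_z$ a free $\K_z(D(\bi))$-module of rank one, generated in degree $-c(\bi)$.
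\end{lemma}

\begin{proof}
The dots are triangular in the shuffle basis. The diagonal entry of $x_r$ is $z$ or $-z$ according as the rung points right or left. So, after inverting $z$, the weight space is a direct sum of joint eigenlines, one for each orientation. On such a line $X_r$ acts by $z$ if its circle has white on its left, and by $-z$ otherwise. This proves the first assertion and the relation $X_r^2=z^2$. We index the eigenlines by the signs $\epsilon\in\{\pm1\}^c$ of the eigenvalues, where $c=c(\bi)$.

We next construct a bilinear form. Let $V_z^*=\Hom_{\C[z]}(V_z,\C[z])$, made a module through the anti-involution. Let $\beta$ be the content of $L(I,J)$, and let $h$ be its size. After inverting $z$, the module $L^z(I,J)\boxtimes L^{-z}(I,J)$ is a direct summand of the restriction of $V_z$ to $R_\beta\otimes R_\beta$, being the $hz$-eigenspace of the central element $x_1+\dots+x_h$. It is self-dual, so it also embeds in $V_z^*[z^{-1}]$. Frobenius reciprocity gives a non-zero homogeneous map $V_z[z^{-1}]\to V_z^*[z^{-1}]$.

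After multiplication by a power of $z$, this map sends $V_z$ into $V_z^*$ and is non-zero modulo $z$. As $V(\bd)$ is simple, it is an isomorphism modulo $z$, and hence an isomorphism. It has degree zero, because both sides have the same graded rank by Corollary \ref{cor simple}. We obtain a non-degenerate $\C[z]$-valued form of degree zero on $e(\bi)V_z$, for which the dots are self-adjoint. Distinct eigenlines are orthogonal, so the form is non-zero on each of them.

Let $v\neq0$ have degree $-c$. Write $v=\sum_\epsilon v_\epsilon$ along the eigenlines, and put $w_\epsilon=\langle v_\epsilon,v_\epsilon\rangle$. For a proper subset $U$ of the circles, the element
\[ \Big\langle\prod_{C\in U}X_C\,v,\ v\Big\rangle=z^{|U|}\sum_\epsilon w_\epsilon\prod_{C\in U}\epsilon_C \]
of $\C[z]$ has negative degree, and so vanishes. Thus $w_\epsilon$ is proportional to the product of all the signs $\epsilon_C$. Some $w_\epsilon$ is non-zero, so all are. Hence every $v_\epsilon$ is non-zero, and $f\mapsto fv$ is injective on $\K_z(D(\bi))$. It is surjective by comparison of graded dimensions.
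\end{proof}

\subsection{Ribbons}
A \emph{ribbon} is a triple $\alpha=(p,p',B)$ with $p<p'$ and $B\subset\{p+1,\dots,p'-1\}$. Put
\[ L_\alpha=L(B\cup\{p\},B\cup\{p'\}). \]
Its legal words are the arrangements of $p,\dots,p'-1$ in which $j$ precedes $j-1$ exactly when $j\in B$. A single letter is a ribbon with $p'=p+1$.

Let $R$ be the quiver Hecke algebra of this content, and let $y_j\in R$ be the dot on the letter $j$. As the letters are distinct, $y_j$ is central. For each $Y\subset\{p+1,\dots,p'-1\}$, choose a legal word $\bi_Y$ of $(p,p',Y)$. By the basis theorem, $e(\bi_Y)Re(\bi_{Y'})$ is free over $\C[y_p,\dots,y_{p'-1}]$ on one permutation element $\psi_{Y,Y'}$. By \eqref{eq quadratic},
\begin{equation}\label{eq compose}
\psi_{Y,Y'}\psi_{Y',Y''}=\psi_{Y,Y''}\prod_{j\in(Y\triangle Y')\cap(Y'\triangle Y'')}(y_{j-1}-y_j).
\end{equation}
Let $P_\alpha$ be the cube complex with $Re(\bi_Y)$ in homological degree $|Y\triangle B|$. Its edges are right multiplications by the elements $\psi_{Y,Y'}$, with the usual signs. The next lemma is a case of the resolutions of root modules in \cite{BKM}.

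\begin{lemma}\label{lem resolution}
The cone of $y_\alpha:=y_p$ on $P_\alpha$ is a projective resolution of $L_\alpha$.
\end{lemma}

\begin{proof}
Words differing by interchanges of non-adjacent letters have isomorphic weight spaces, so we need only examine $e(\bi_Y)P_\alpha$. By \eqref{eq compose}, this is a tensor product over $\C[y_p,\dots,y_{p'-1}]$ of two-term complexes indexed by $j$. The $j$-th differential is $1$ if $j\in Y\triangle B$, and $y_{j-1}-y_j$ otherwise. The complex is thus acyclic for $Y\neq B$, and is a Koszul resolution of $\C[y_p]$ for $Y=B$. So $P_\alpha$ resolves $L_\alpha^z$, on which $y_p$ acts as $z$.
\end{proof}

\subsection{The Cube}
A sequence of ribbons is \emph{admissible} for $\bd$ if, starting from $1_I+1_{I'}$ and adding $\varepsilon_{p'}-\varepsilon_p$ for each ribbon in turn, all labels stay in $\{0,1,2\}$ and one arrives at $1_J+1_{J'}$. We draw its diagram $D$ as for words, with a horizontal segment from $p$ to $p'$ for each ribbon. This segment crosses a vertical one at each intermediate position $j$ with label $1$. We let it pass over if $j\in B$, and under otherwise.

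Let $P$ be the convolution product of the complexes $P_\alpha$, in the order of the sequence.

\begin{proposition}\label{prop closed}
If $\bd$ is closed, then $\Hom(P,V(\bd))\cong\K\br D$ up to a shift. The dot on a letter $j$ of a ribbon acts as $\pm X_o$, where $o$ is the point over $j+\frac12$ on its horizontal segment.
\end{proposition}

\begin{proof}
We prove this for $V_z$ and $\K_z$, and then set $z=0$. The complex $\Hom(P,V_z)$ is a cube whose vertices are the spaces $e(\bi)V_z$, with $\bi$ a concatenation of words $\bi_Y$. There is one direction for each ribbon and each intermediate position $j$.

If the label at $j$ just before the ribbon is $0$, only words with $j\notin Y$ are admissible. If it is $2$, only those with $j\in Y$ are. Such directions contribute only a shift. If the label is $1$, both choices are allowed. The choice $j\in Y$ joins west to north and south to east, and the other choice gives the other smoothing. So the non-zero vertices form the cube of resolutions of $D$, the $0$-smoothing being the choice that agrees with $B$.

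All resolutions inherit the checkerboard colouring of $D$, so the sign relating a dot to $X_o$ is the same at every vertex. Using Lemma \ref{lem cyclic}, choose a generator at each vertex and identify that vertex with $\K_z(D(\bi))$.

Consider an edge map $\phi$, without its cube sign. It has degree one and commutes with all dots. The rungs $j-1$ and $j$ lie on the two different local arcs of either smoothing. By \eqref{eq compose}, the composite of $\phi$ with the reverse map, in either order, is $y_{j-1}-y_j$. This is non-zero at the vertex where the two rungs lie on different circles. Hence $\phi\neq0$.

If the edge merges two circles, then $\phi(1)$ is a scalar for degree reasons. If it splits a circle into $C'$ and $C''$, then $\phi(1)$ is a linear form in $z$ and the $X_C$ which is killed by $X_{C'}-X_{C''}$. Such a form is a multiple of $X_{C'}+X_{C''}$. In both cases $\phi$ is a non-zero multiple of the saddle map of $\K_z$.

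The squares of both cubes commute. A composite of two saddle maps of $\K_z$ is never zero, as one sees by setting all $X_C=z$. So the scalars form a $\C^\times$-valued $1$-cocycle on the cube. It is a coboundary, and rescaling the generators makes all the scalars equal to $1$. Finally, any two choices of cube signs give isomorphic complexes.
\end{proof}

\begin{corollary}\label{cor tangle}
Suppose that $I'\setminus I=\{a,a+1\}$ and $J'\setminus J=\{b,b+1\}$. Then
\[ \Hom(P,V(\bd))\cong\F\br D \]
up to a shift, with the dots acting as in Proposition \ref{prop closed}.
\end{corollary}

\begin{proof}
Let $\widehat\bd$ be the closed datum given by $I\cup\{a\}$ and $J\cup\{b+1\}$. A word $\bi$ is admissible for $\bd$ if and only if $(a,\bi,b)$ is admissible for $\widehat\bd$, and then $D(a,\bi,b)=\widehat{D(\bi)}$. Orienting one such diagram shows that $\widehat\bd$ does have legal words.

The quiver Hecke algebra of the middle letters acts on $W=\bigoplus_\bi e(a,\bi,b)V(\widehat\bd)$. This action commutes with the first and last dots, whose squares vanish. Let $W'$ be the kernel modulo the image of the last dot, computed on the cokernel of the first. By Lemma \ref{lem cyclic} and \eqref{eq F}, we have $e(\bi)W'\cong\F(D(\bi))$ for admissible $\bi$. By Corollary \ref{cor simple}, the weight spaces of $W'$ have the same dimensions as those of the simple module $V(\bd)$. Hence $W'\cong V(\bd)$.

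Apply Proposition \ref{prop closed} to our sequence, with the letter $a$ added at the start and $b$ at the end. It gives $\Hom(P,W)\cong\K\br{\widehat D}$ up to a shift. The terms of $P$ are projective, so $\Hom(P,W')$ is obtained from this complex by performing \eqref{eq F} in each degree.
\end{proof}

\section{The Representations Attached to a Tangle}\label{sec construction}

\subsection{A Normal Form}
Draw a tangle $T$ from left to right, and cut the diagram by vertical lines into $\ell$ slices. Each slice is to contain one event: a \emph{birth} of two strands, a \emph{death} of two strands, or a \emph{crossing}. We may assume the following.
\begin{enumerate}
\item[(a)] At every crossing, the strand which ascends from left to right passes over.
\item[(b)] In every initial sequence of slices there are at least as many births as deaths.
\end{enumerate}
For (a), rotate each offending crossing in the plane by a right angle, at the cost of one birth and one death. For (b), draw the lower left end out into a zigzag running along the bottom of the whole diagram.

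Take coordinates $(p,\eta)$ in the plane, and regard integers as points of the axis $\eta=0$. By a planar isotopy we place the $u$-th event on the axis over $[2u-1,2u]$, as follows.
\begin{itemize}
\item At a birth, two strands issue from $2u-1$ and pass above $2u$.
\item At a death, two strands pass below $2u-1$ and meet at $2u$.
\item At a crossing, the under-strand follows the axis from $2u-1$ to $2u$. We call this segment an \emph{underpass}. The over-strand passes below $2u-1$ and above $2u$.
\end{itemize}
The other strands avoid the axis over $[2u-1,2u]$. The left ends of the tangle are the points $-1$ and $0$, and the strand from $-1$ passes above $0$. The right ends are $2\ell+2$ and $2\ell+3$. Both strands pass below $2\ell+1$, and the strand to $2\ell+3$ passes below $2\ell+2$. Over the intervals $(2u,2u+1)$, $0\leq u\leq\ell$, strands may cross the axis freely. This is what makes the placement possible.

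Cut the diagram at the integer points that it contains. We obtain $k$ underpasses, one for each crossing, and $N=\ell+2$ further \emph{arcs}. Each arc is the graph of a function on an interval $[p,p']$. Two arcs can meet only at a common left end or a common right end. An arc defines the ribbon $(p,p',B)$, where $B$ is the set of integers below which it passes. Call these ribbons $\alpha_1,\dots,\alpha_N$, in any order, and put
\[ M=L_{\alpha_1}\circ\dots\circ L_{\alpha_N}. \]
Let $\mathbf g$ be the increasing word formed by the letters $2u-1$ of the underpasses.

Define $\bd$ by
\begin{gather*}
I=\{1,3,\dots,2\ell+1\},\qquad I'=I\cup\{-1,0\},\qquad J'=J\cup\{2\ell+2,2\ell+3\},\\
J=\{2\ell+1\}\cup\{2u-1:\text{$u$ is a crossing}\}\cup\{2u-1,\,2u:\text{$u$ is a death}\}.
\end{gather*}
Condition (b) gives \eqref{eq exists} for both pairs, so $\bd$ is a nested datum.

\subsection{Three Lemmas}

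\begin{lemma}\label{lem diagram}
The letters of $\mathbf g$ followed by $\alpha_1,\dots,\alpha_N$ form an admissible sequence for $\bd$. Its diagram $D$ represents $T$, up to two-strand braids at the ends.
\end{lemma}

\begin{proof}
The successive labels are $2,1,0$ at a birth point and $0,1,2$ at a death point. They are $2,1,2$ and $0,1,0$ at the two ends of an underpass, $1,0$ at a left end of $T$, and $0,1$ at a right end. The other labels do not change. This proves admissibility.

In $\mathbb R^3$, with coordinates $(p,\eta,h)$, lift the $r$-th piece of the sequence to height $h=r$. Join pieces with a common endpoint by a vertical segment. Continue the left ends downwards and the right ends upwards. Seen from $h=+\infty$, the result is our diagram of $T$, because the underpasses are the lowest pieces. Seen from $\eta=-\infty$, it is $D$, because an arc is in front of the vertical segment at $j$ exactly when it passes below $j$.

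In the slab $\frac12\leq p\leq2\ell+\frac32$, the two views differ by a rotation about the $p$-axis. Such a rotation changes a tangle only by braids at its ends. Outside the slab, $D$ consists of two two-strand braids, each bent through a right angle.
\end{proof}

\begin{lemma}\label{lem irreducible}
The module $M$ is simple.
\end{lemma}

\begin{proof}
By Theorem \ref{thm kkko}(2), it suffices to treat two arcs $\alpha$ and $\alpha'$. We may assume that $\alpha'$ is weakly below $\alpha$ wherever both are defined. The module $L_{\alpha'}$ is unchanged if we add to its initial and final sets the same positions outside the interval of $\alpha'$. Add in this way all such positions which lie in the interval of $\alpha$.

Now let $j$ lie in both intervals. If $\alpha$ passes below $j$, so does $\alpha'$. If $\alpha$ starts at $j$, then $\alpha'$ starts at $j$ or passes below it. The same holds for ending at $j$. Thus the initial and final sets of $\alpha$ are contained in those of $\alpha'$, and Corollary \ref{cor simple} applies.
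\end{proof}

\begin{lemma}\label{lem last}
If $i$ is the last letter of a word of $M$, then $i+1\in I$.
\end{lemma}

\begin{proof}
The letter $i$ ends a legal word of some arc. Suppose that $i+1\notin I$. Then $i$ is $-1$, $2\ell+1$, $2\ell+2$, or $2u-1$ with $1\leq u\leq\ell$. In each case the normal form shows that every arc over $[i,i+1]$ passes below $i$ or above $i+1$. So in each of its legal words, $i$ precedes $i-1$ or $i+1$. This is a contradiction.
\end{proof}

\begin{definition}\label{def reps}
Let $\tau$ be the representation of $\G_m$ corresponding to $M$, and put $n=m+k+1$. Choose an irreducible cuspidal representation $\rho$ of $\G_{k+1}$, ramified if $k=0$. We set
\[ \pi_1=\nu^{-1/2}(\tau\times\rho), \]
and let $\pi_2$ be the representation corresponding to $V(\bd)$.
\end{definition}

By Lemma \ref{lem diagram}, the content of $\pi_2$ is the sum of those of $\mathbf g$ and $\tau$. So $\pi_2$ is a representation of $\G_{n-1}$, and it is irreducible by Corollary \ref{cor simple}. The representation $\pi_1$ of $\G_n$ is irreducible by Lemma \ref{lem irreducible}, since $\rho$ is not on the cuspidal line of $\tau$. At most $\ell+2$ strands lie over each of the $2\ell+4$ unit intervals, so
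\begin{equation}\label{eq size}
n\leq2(\ell+2)^2+1.
\end{equation}

\section{Main Reduction Lemma}\label{sec reduction}

Let $\beta$ be the content of $M$, and let $V_{\mathbf g}=\bigoplus_\bi e(\mathbf g,\bi)V(\bd)$, regarded as an $R_\beta$-module.

\begin{lemma}\label{lem reduction}
We have $\Ext^*_{\G_{n-1}}(\pi_1,\pi_2)\cong\Ext^*_{R_\beta}(M,V_{\mathbf g})$.
\end{lemma}

\begin{proof}
By the product rule for derivatives, $\nu^{1/2}\pi_1^{(j+1)}$ is glued from $\tau^{(j+1)}\times\rho$ and, when $j\geq k$, from $\tau^{(j-k)}$. The first piece has no extensions with ${}^{(j)}\pi_2$, because of $\rho$. So the group \eqref{eq layers} vanishes for $j<k$, and equals
\[ \Ext^*\big(\tau^{(j-k)},{}^{(j)}\pi_2\big) \]
for $j\geq k$.

\textbf{Claim:} This group vanishes for $j>k$.

Otherwise $\tau^{(j-k)}$ and ${}^{(j)}\pi_2$ have irreducible subquotients with a common content $\beta_0$. Then $M$ has a word $(\bi,\mathbf j)$, where $\bi$ has content $\beta_0$ and $\mathbf j$ is non-empty. The last letter $i$ of $\mathbf j$ satisfies $i+1\in I$, by Lemma \ref{lem last}. Also, a Jacquet module of $\pi_2$ has an irreducible subquotient $\omega\boxtimes\omega'$, where $\omega$ is generic and has the content of $(\mathbf g,\mathbf j)$.

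A generic irreducible representation embeds in the product of its cuspidal support, arranged with weakly decreasing exponents \cite{Ze}. So $\omega$ has a weakly increasing word. Hence some word of $V(\bd)$ begins with a weakly increasing word containing $i$. This occurrence of $i$ belongs to a legal word for $(I,J)$ or $(I',J')$, and is not preceded by the letter $i+1$. But $i+1\in I\subset I'$, so the position $i+1$ is still occupied and the move is illegal. This proves the claim.

Only the layer $j=k$ remains, and therefore
\[ \Ext^*_{\G_{n-1}}(\pi_1,\pi_2)\cong\Ext^*_{\G_m}(\tau,{}^{(k)}\pi_2). \]
The summand of ${}^{(k)}\pi_2$ with content $\beta$ comes from the summand of $r_{(k,m)}(\pi_2)$ whose first factor has the content of $\mathbf g$. The letters of $\mathbf g$ are distinct odd integers. So there is only one irreducible representation with this content. It is generic, and its $\mathbf g$-weight space is a line.

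On finite length representations with this content, Whittaker coinvariants and the $\mathbf g$-weight space are thus exact functors taking the unique simple object to a line. Both are pro-represented by its projective cover, so they are isomorphic. The summand of ${}^{(k)}\pi_2$ therefore corresponds to $V_{\mathbf g}$, and Theorem \ref{thm equivalence} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm formula}}\label{sec proof formula}

Let $P$ be the complex attached to the sequence of Lemma \ref{lem diagram}. The complex attached to a single letter is a free module of rank one. By Corollary \ref{cor tangle} we get
\[ C:=\Hom_{R_\beta}(P_{\alpha_1}\circ\dots\circ P_{\alpha_N},V_{\mathbf g})=\Hom(P,V(\bd))\cong\F\br D \]
up to a shift. By Lemma \ref{lem diagram}, the cohomology of $C$ is a shift of $\SKh^*(T)$. By Lemmas \ref{lem resolution} and \ref{lem reduction}, the space $\Ext^*_{\G_{n-1}}(\pi_1,\pi_2)$ is the cohomology of the Koszul cochain complex of the commuting endomorphisms $y_{\alpha_1},\dots,y_{\alpha_N}$ of $C$. Each of them is $\pm X_o$ for a point $o$ of $D$.

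Suppose that $o$ and $o'$ lie on one strand, on opposite sides of a crossing. Let $H$ be the reverse saddle at that crossing, with the cube signs. The neck-cutting relation gives the standard identity
\[ dH+Hd=X_o+X_{o'}. \]
Moreover $H$ commutes with the dot at every point of $D$ away from the crossings. Since $T$ has no closed component, we can slide any dot in this way to an endpoint, where $\F$ sends it to zero. So each $y_{\alpha_j}$ is null-homotopic on $C$, by a homotopy which commutes with all of $y_{\alpha_1},\dots,y_{\alpha_N}$.

Let $C_j$ be the Koszul complex of the first $j$ endomorphisms. The homotopy for $y_{\alpha_{j+1}}$ extends to $C_j$, so $C_{j+1}\cong C_j\oplus C_j[-1]$. By induction, $H^*(C_N)\cong H^*(C)\otimes\bigwedge^*\C^N$. \qed

\section{Proof of Theorem \ref{thm unknot}}\label{sec proof unknot}

Cut $K$ open to a long knot running horizontally, and replace it by two parallel strands with the zero framing. Bend both ends of the lower strand downwards, and both ends of the upper strand upwards. This is a tangle $T_K$, read from bottom to top. Let $(\pi_1,\pi_2)$ be the pair attached to it.

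A diagram of $K$ yields a sliced diagram of $T_K$ in polynomial time. The multisegment of an irreducible product is the sum of those of its factors. So \eqref{eq ladder} and \eqref{eq size} give the last assertion of the theorem. By Theorem \ref{thm formula}, it remains to prove the following lemma. A related detection result for split tangles is in \cite{KLMWZ}; we argue directly from Theorem \ref{thm km}.

\begin{lemma}
We have $\SKh^*(T_K)=0$ if and only if $K$ is the unknot.
\end{lemma}

\begin{proof}
Write $\one$ for the diagram with two vertical strands, and $\be$ for the other crossingless diagram without circles. If $K$ is trivial, then $T_K$ is isotopic to $\be$, and $\F(\be)=0$.

Conversely, suppose that $\SKh^*(T_K)=0$. By delooping and Gaussian elimination \cite{BN2}, the complex $\br{T_K}$ is homotopy equivalent to a bounded complex of shifted copies of $\one$ and $\be$, in which no entry of the differential is invertible. The entries between copies of $\one$ then lie in the ideal generated by dots. Applying $\F$ gives a complex with zero differential and one basis vector for each copy of $\one$. So only copies of $\be$ occur.

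Let $\sigma$ be the two-strand crossing whose $0$-smoothing is $\one$. Consider the complex
\[ \Omega=\big(\one\longrightarrow\be\xrightarrow{\,X_--X_+\,}\be\longrightarrow\one\big), \]
where the outer maps are saddles and $X_\pm$ are the dots on the two arcs of $\be$. Its first three terms form the standard simplification of $\br{\sigma^2}$; compare \cite{CK}. Put $A=\C[X]/X^2$. Stacking $\Omega$ on $\be$ and delooping gives the tensor product of $\be$, over the algebra $A$ of its top dot, with
\[ A\longrightarrow A\otimes A\xrightarrow{\,X\otimes1-1\otimes X\,}A\otimes A\longrightarrow A. \]
The outer maps are comultiplication and multiplication. This is an acyclic bounded complex of free $A$-modules, so it is contractible. Hence stacking $\Omega$ on any bounded complex of copies of $\be$ gives a contractible complex. It follows that $\br{T_K\sigma^2}$ and $\br{T_K}$ are homotopy equivalent up to shifts.

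Now close both tangles as one closes a braid. The resulting knots have reduced Khovanov homologies of the same dimension. The closure of $T_K$ bounds the band between the two parallel strands, so it is the unknot. By Theorem \ref{thm km}, the closure of $T_K\sigma^2$ is trivial as well. This closure is obtained by clasping the two ends of the band, so it is a Whitehead double of $K$. A double of a non-trivial knot is non-trivial \cite[Chapter 4D]{Rol}. Therefore $K$ is the unknot.
\end{proof}

\section{A Final Remark}\label{sec final}

We write out the construction when $T$ is a single crossing, so that $\ell=k=1$ and $N=3$. The ribbons are
\[ (-1,1,\emptyset),\qquad(0,4,\{1,3\}),\qquad(2,5,\{3,4\}), \]
and $I=J=\{1,3\}$. For a cuspidal representation $\rho$ of $\G_2$, we obtain the following representations of $\G_{11}$ and $\G_{10}$:
\begin{align*}
\pi_1&=\nu^{-1/2}\big(Q([0,1])\times Q([0,0],[-2,-1],[-3,-3])\times Z([-4,-2])\times\rho\big),\\
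\pi_2&=Q([0,1],[-2,0],[-3,-1],[-4,-3]).
\end{align*}
The complex $C$ has a single non-zero vertex, given by the sets $Y=\{0\}$, $\{1,2,3\}$ and $\{3,4\}$. It is a line in degree $2$. So $\Ext^i_{\G_{10}}(\pi_1,\pi_2)$ has dimension $1,3,3,1$ for $i=2,3,4,5$, and vanishes in all other degrees.

\end{document}
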